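\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\numberwithin{equation}{section}

\title[Detecting exotic spheres in high dimensions]{Detecting exotic spheres in almost all dimensions not congruent to 4 modulo 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Behrens, Hill, Hopkins, and Mahowald determined which even dimensions below $140$, other than $4$, contain exotic spheres, and later work has added various congruence classes of dimensions. We show that exotic $n$-spheres exist for almost all $n \not\equiv 4 \pmod 8$: for some $\delta>0$, the number of exceptions up to $X$ is $O(X^{1-\delta})$. The exotic spheres come from divided beta elements $\beta_{tp^m/j}$, which we construct for $j$ as large as a fixed multiple of $p^m$.
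\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Theta_n$ be the Kervaire-Milnor group of homotopy $n$-spheres. When $n \ge 5$, its elements are the oriented diffeomorphism classes of smooth manifolds homeomorphic to $S^n$, so it is non-zero exactly when there is an exotic $n$-sphere. This paper concerns the question:
$$ \text{\it How rare are the dimensions $n$ with $\Theta_n = 0$?} $$
Wang and Xu conjecture that the only such $n \ge 5$ are $5$, $6$, $12$, $56$, and $61$ \cite{WangXu}.

In odd dimensions the conjecture is a theorem, by work of Kervaire-Milnor \cite{KM}, Browder \cite{Browder}, Hill-Hopkins-Ravenel \cite{HHR}, and Wang-Xu \cite{WangXu}. For even $n \ge 6$ there is an exact sequence \cite{KM}
\begin{equation}\label{eq:KM}
0 \to \Theta_n \to \coker J_n \xrightarrow{\Phi_K} \ZZ/2,
\end{equation}
where $J_n : \pi_n SO \to \pi_n^s$ is the $J$-homomorphism and $\Phi_K$ is the Kervaire invariant, which vanishes unless $n \equiv 2 \pmod 4$. Our starting point is the main theorem of \cite{BHHM}.

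\begin{thm}[Behrens-Hill-Hopkins-Mahowald]\label{thm:BHHM}
Let $0<n<140$ be even and different from $2$, $4$, $6$, $12$, and $56$. Then $\Phi_K$ has non-zero kernel on $\coker J_n$.
\end{thm}

Beyond this range, most of what is known comes from periodic families. The families of Adams \cite{Adams}, Behrens-Hill-Hopkins-Mahowald \cite{BHHM}, Behrens-Mahowald-Quigley \cite{BMQ}, and Carrick-Davies \cite{CD} give exotic spheres in $58$ of the $96$ even congruence classes modulo $192$. A few more classes follow from the self-map constructed in \cite{BMQ}, and further congruence classes come from beta elements and their products at odd primes \cite{Smith}, \cite{Oka}, \cite{BP}. Hou, Kong, and Xu recently used beta elements to show that complex projective spaces have exotic smooth structures in a set of dimensions of density one \cite{HKX}. For spheres, to our knowledge, the only even class modulo $8$ in which such a statement was available is the class $n \equiv 2$ covered by Adams.

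We obtain it for two of the three remaining classes.

\begin{thm}\label{thm:main}
There are constants $c, \delta > 0$ such that, for all but $O(X^{1-\delta})$ of the even integers $0<n \le X$ with $n \not\equiv 4 \pmod 8$, the group $\coker J_n$ has at least $n^c$ elements of Kervaire invariant $0$.
\end{thm}

Together with the results recalled above, this has the following consequence.

\begin{cor}\label{cor:main}
With $O(X^{1-\delta})$ exceptions, every $n \le X$ for which $S^n$ has a unique differentiable structure is congruent modulo $192$ to one of
$$ 4,\ 12,\ 36,\ 44,\ 76,\ 84,\ 92,\ 108,\ 132,\ 140,\ 172,\ 180,\ 188. $$
\end{cor}

The elements we use are the divided beta elements of Miller-Ravenel-Wilson \cite{MRW}. For $t$ prime to $p$, the class $\beta_{tp^m/j}$ is defined on the $2$-line of the Adams-Novikov spectral sequence for $j$ up to roughly $p^m + p^{m-1}$. The problem is to show that it survives. For $p \ge 5$ and $t \ge 2$, Oka did so when $j \le 2^{m-1}p$ \cite{Oka}, and there are sharper results for $m = 2$ \cite{Shimomura}, \cite{HongWang}. Oka's range is an exponentially small part of the algebraic range. We show that a fixed proportion survives, at every prime.

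\begin{thm}\label{thm:beta}
For each prime $p$ there is an integer $k$ such that $\beta_{tp^{k+s}/j}$ is a permanent cycle whenever $t \ge 1$, $s \ge 0$, and $1 \le j \le p^s$, provided that $j \equiv 3 \pmod 4$ if $p = 2$.
\end{thm}

Each large value of $s$ now accounts for the same positive proportion of dimensions, and Theorem~\ref{thm:main} follows by counting digits at the primes $2$ and $3$. The same count bounds the size of the stable stems from below.

\begin{cor}\label{cor:rank}
For each prime $p$ there is a constant $c > 0$ such that, for all large $X$,
$$ \frac{1}{X}\sum_{0<n \le X} \rank_p \pi_n^s \ge c \log X. $$
\end{cor}

Burklund asked for a proof that this average is unbounded \cite[Challenge~1.8]{Burklund}. An answer by a different route, the failure of the telescope conjecture, has been announced by Burklund, Carmeli, Hahn, Levy, Schlank, and Yanovski (cf.\ \cite[Sec.~1.5]{BHLS}).

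Our results are asymptotic, and we do not compute the constants. They complement Theorem~\ref{thm:BHHM} without containing it. They also give nothing new when $n \equiv 4 \pmod 8$, so we do not settle dimension $140$.

\subsection*{Organization of the paper}$\quad$

In Section~\ref{sec:J}, we set up a Hurewicz homomorphism which detects elements of $\coker J$, and obtain our initial elements from the periodicity theorem.

In Section~\ref{sec:strategy}, we outline the construction and its antecedents.

In Section~\ref{sec:band}, we bound the degree in which $v_1$-periodic homotopy classes of a finite complex become actual homotopy classes.

In Section~\ref{sec:D}, we construct small finite models for iterated extended powers of the Moore spectrum.

In Section~\ref{sec:frob}, we use these models to raise beta elements to $p^s$th powers.

In Section~\ref{sec:order}, we bound the order of the resulting elements and prove Theorem~\ref{thm:beta}.

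In Section~\ref{sec:count}, we count dimensions and prove Theorem~\ref{thm:main} and the corollaries.

\subsection*{Conventions}

Spectra are localized at a prime $p$, and $q = 2p-2$. A \emph{constant} depends only on $p$. We write $\doteq$ for equality up to a unit in $\FF_p$, and we say that $p^e$ \emph{kills} $Z$ if $p^e \cdot 1_Z$ is null. The Moore spectrum $M(p^e)$ has cells in dimensions $0$ and $1$, and $\iota$ denotes its bottom cell. We put $V = M(p)$. It is killed by $p$ if $p$ is odd, and by $4$ if $p = 2$.

We let $L$ denote localization with respect to $p$-local $K$-theory. It is smashing, and agrees with $K(1)$-localization on spectra killed by a power of $p$ \cite{Bousfield}.

Let $\Hb$ be the fiber of $S \to H\FF_p$. A map $Z \to Z'$ has \emph{filtration $\ge \sigma$} if it lifts to $\Hb^{\sigma} \wedge Z'$, where $\Hb^\sigma$ is the $\sigma$-fold smash power. These lower bounds add under composition and smash product, and are preserved by Spanier-Whitehead duality. Since $LH\FF_p = 0$, we have $L(\Hb^\sigma \wedge Z) = LZ$.

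\section{Beta elements and the cokernel of $J$}\label{sec:J}

Define $\Gamma$ by the fiber sequence
$$ \Gamma \to S \to LS. $$
It is a non-unital $E_\infty$-ring, being the fiber of a map of $E_\infty$-rings. By \cite[Sec.~6]{Ravenel}, its $MU$-Hurewicz homomorphism takes the form
$$ h : \pi_n \Gamma \to MU_n\Gamma = \big(MU_*/(p^\infty, v_1^\infty)\big)_{n+2}. $$
If some $u \in \pi_*\Gamma$ has $h(u) = v_2^t/(pv_1^j)$, then $\beta_{t/j}$ is a permanent cycle, by the geometric boundary theorem.

\begin{lem}\label{lem:inject}
For even $n \ge 2$, the map $\pi_n\Gamma \to (\coker J_n)_{(p)}$ is injective.
\end{lem}

\begin{proof}
By the computation of $\pi_*LS$ \cite{Bousfield}, \cite[Sec.~8]{Ravenel}, together with \cite{Adams}, the map $\pi_{n+1}S \to \pi_{n+1}LS$ is onto, and the image of $J_n$ injects into $\pi_nLS$. The first fact identifies $\pi_n\Gamma$ with the kernel of $\pi_nS \to \pi_nLS$. The second shows that this kernel meets the image of $J_n$ trivially.
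\end{proof}

\subsection*{Self-maps}

Fix an Adams self-map of $V$, of degree $q$ and filtration $1$ if $p$ is odd, and of degree $8$ and filtration $4$ if $p = 2$. Its iterates
$$ v_1^i : \Sigma^{qi} V \to V $$
are $L$-equivalences of filtration $\ge i$. More generally, for $e \ge 2$ there is an $L$-equivalence $\Sigma^{qp^e}M(p^e) \to M(p^e)$ \cite{Adams}, \cite{CK}. In particular, $M(4)$ has one of degree $8$.

The primitives of $MU_*/p$ are $\FF_p[v_1]$. So an $L$-equivalence $v : \Sigma^{qi}M(p^e) \to M(p^e)$ acts on $MU$-homology by a unit multiple of $v_1^i$ modulo $p$. It follows that if $f$ is a map from a suspension of $M(p^e)$ to an $MU$-module, and $p \cdot f\iota = 0$, then
\begin{equation}\label{eq:v1}
f v \iota \doteq v_1^i \cdot f\iota.
\end{equation}

\subsection*{The initial elements}

Put $\chi = 1$ if $p = 2$, and $\chi = 0$ otherwise.

\begin{lem}\label{lem:seed}
Let $\ell$ be a positive multiple of $4$. There is a $k \ge 2$ such that for every $t \ge 1$ there is a map $x' : \Sigma^{m'}V \to \Gamma$ with
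$$ x' \circ v_1^{3\ell} = 0, \qquad h(x'\iota) \doteq \frac{v_2^{tp^k}}{p\,v_1^{3\ell-\chi}}. $$
The integer $m'$ is even, and is divisible by $8$ if $p = 2$.
\end{lem}

\begin{proof}
Let $C$ be the cofiber of $v_1^{3\ell}$, and let $C'$ be its dual, suspended $3\ell q+2$ times. Then $C'$ is a generalized Moore spectrum with $MU_*C' = MU_*/(p,v_1^{3\ell})$. By the periodicity theorem \cite{HS}, it has a self-map $\phi$ inducing multiplication by $v_2^{p^k}$ for some $k \ge 2$.

Let $w_0 \in \pi_{2\chi}C'$ be the bottom cell if $p$ is odd. If $p=2$, let it be the image of a class in $\pi_2V$ which projects to $\eta$ on the top cell. In both cases $w_0$ has Hurewicz image $v_1^\chi$.

The class $\phi^t w_0$ is dual to a map $\Sigma^{m'}C \to S$, where
$$ m' = 2(p^2-1)tp^k + 2\chi - 3\ell q - 2. $$
Since $LC = 0$, this map lifts uniquely to $\Gamma$. Let $x'$ be the restriction of the lift to $\Sigma^{m'}V$. Then $x'\iota$ is the image of $\phi^tw_0$ under the unique lift $C' \to \Sigma^{3\ell q+2}\Gamma$ of the projection to the top cell. Up to a unit, this lift induces $f \mapsto f/(pv_1^{3\ell})$ on $MU$-homology.
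\end{proof}

\section{The strategy for taking powers of beta elements}\label{sec:strategy}

Suppose that $x : \Sigma^mV \to \Gamma$ has $h(x\iota) = z/p$, where $z \in v_1^{-1}MU_*/p$. Put $N = p^s$. If $z = v_2^t/v_1^j$, then $z^N = v_2^{tN}/v_1^{jN}$ has the same ratio of exponents. So to prove Theorem~\ref{thm:beta} we would like to realize $z^N/p$. The $K(1)$-local power operation $\theta$ has the right effect on such fractions, but it cannot be applied in $\Gamma$, which is $K(1)$-acyclic. We apply it in the source of $x$ instead.

\begin{enumerate}
\item The multiplication on $\Gamma$ turns $x$ into a map $x_s : T_s(\Sigma^mV) \to \Gamma$, where $T_s$ is a truncation of the $s$-fold iterated extended power. Tate vanishing shows that a truncation with cells in only $O(N)$ consecutive dimensions still carries $\theta^s$ after $K(1)$-localization.

\item On such a complex, $K(1)$-local homotopy classes lift to actual homotopy classes as soon as they lie $O(N)$ dimensions above the bottom cell. This realizes $v_1^iz^N/p$ with $i = O(N)$. The implied constant does not depend on $x$, so the factor $v_1^i$ is harmless when $j$ is large.

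\item If $x$ is sufficiently divisible by $v_1$, then every $x_s$ has square zero, and this keeps the order of $x_s$ from growing with $s$. We can then use a fixed Adams self-map to fill in the smaller denominators.
\end{enumerate}

Using extended powers to realize algebraic $p$th powers is an old idea, treated systematically by Bruner in \cite{BMMS}. Step (3) is modeled on the inductive approach to the Kervaire invariant problem of Barratt-Jones-Mahowald \cite{BJM}, in which an element of order $2$ and square zero produces the next element. The operation $\theta$ is due to McClure \cite[Ch.~IX]{BMMS}, and we use it in the form given by Hopkins \cite{Hopkins}. Step (2) rests on the theorem of Mahowald, Miller, and Burklund-Hahn-Senger which we recall next.

\section{$v_1$-periodicity and Adams filtration}\label{sec:band}

\begin{thm}[Mahowald, Miller, Burklund-Hahn-Senger]\label{thm:band}
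There are a real constant $0 < \mu < 1/q$ and an integer constant $c_0 \ge 1$ such that the following hold for $n \ge c_0$.
\begin{enumerate}
\item In the Adams spectral sequence for $V$, no non-zero differential $d_r$ with $r > c_0$ has its target in stem $n$ and filtration $\ge \mu n + c_0$.
\item The map $\pi_nV \to \pi_nLV$ is injective on the subgroup of elements of filtration $\ge \mu n + c_0$.
\item It is surjective on the subgroup of elements of filtration $\ge n/q - c_0$.
\end{enumerate}
\end{thm}

These assertions are part of the statement that $V$ has a \emph{$v_1$-banded vanishing line} \cite[Sec.~13]{BHS}. For odd $p$ this follows from \cite{Miller}; see \cite[Sec.~14]{BHS}. For $p = 2$ it was announced by Mahowald, proved in \cite[Prop.~15.8]{BHS}, and sharpened by Chang \cite{Chang}.

We first put the theorem in a form which behaves well in cofiber sequences, in the manner of \cite{HPS}.

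\begin{lem}\label{lem:ghost}
If $\mu n + c_0 \le \sigma \le n/q - c_0$, then the map
$$ \pi_n(\Hb^{\sigma+c_0} \wedge \Gamma \wedge V) \to \pi_n(\Hb^{\sigma} \wedge \Gamma \wedge V) $$
is zero.
\end{lem}

\begin{proof}
The hypothesis forces $n \ge c_0$. Take $y$ in the source, and for $a \le \sigma + c_0$ let $y_a$ be its image in $\pi_n(\Hb^a \wedge V)$. The class $y_0$ vanishes in $\pi_nLV$, so it is zero by part (2) of Theorem~\ref{thm:band}.

We claim that $y_\sigma = 0$. If not, let $a \le \sigma$ be least with $y_a \ne 0$. Then $y_a$ is the boundary of a class of filtration $a-1$ in the Adams $E_1$-term. The Adams spectral sequence for $\Hb^a \wedge V$ converges, so there is a largest $a'$ such that $y_a$ lifts to $\Hb^{a'} \wedge V$, and $a' \ge \sigma + c_0$. The $E_1$-class therefore supports a non-zero differential of length $a'-a+1 > c_0$ with target in filtration $a'$. This contradicts part (1).

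It follows that the image of $y$ in $\pi_n(\Hb^\sigma \wedge \Gamma \wedge V)$ comes from $\pi_{n+1}LV$. By part (3), the map $\pi_{n+1}(\Hb^\sigma \wedge V) \to \pi_{n+1}LV$ is onto, so this image is zero.
\end{proof}

Let $d \ge 1$ be an integer. We say that a finite spectrum has \emph{size $\le d$} if it is killed by $p^d$ and has a cell structure with all cells in dimensions between $-d$ and $d$. There is no condition on the number of cells.

\begin{prop}\label{prop:linear}
There is an integer constant $c_1 \ge 1$ such that the following hold whenever $Z$ has size $\le d$ and $n \ge c_1d$.
\begin{enumerate}
\item Every element of $\pi_nLZ$ lifts to an element of $\pi_nZ$ of filtration $\ge n/q - c_1d$.
\item An element of $\pi_nZ$ of filtration $\ge \mu n + c_1d$ which vanishes in $\pi_nLZ$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
The spectrum $Z$ is a retract of $Z \wedge M(p^d)$. Filter $Z$ by skeleta, and filter $M(p^d)$ with $d$ quotients equal to $V$. The product filtration on $Z \wedge M(p^d)$ has $3d$ quotients, each a wedge of spectra $\Sigma^iV$ with $|i| \le d$. Applying Lemma~\ref{lem:ghost} once for each quotient, we find that
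\begin{equation}\label{eq:ghost}
\pi_n(\Hb^{\sigma+3c_0d} \wedge \Gamma \wedge Z) \to \pi_n(\Hb^{\sigma} \wedge \Gamma \wedge Z)
\end{equation}
is zero provided that
$$ \mu(n+d) + c_0 \le \sigma \le (n-d)/q - c_0 - 3c_0d. $$
Since $\mu < 1/q$, we may take $c_1$ so large that, for $n \ge c_1d$, this range contains an integer, and so does the corresponding range for $n-1$.

For (1), let $\sigma$ be the largest integer in the range for $n-1$. The boundary map $\pi_nLZ \to \pi_{n-1}(\Hb^\sigma \wedge \Gamma \wedge Z)$ factors through the map (\ref{eq:ghost}) in degree $n-1$, so it is zero. Hence $\pi_n(\Hb^\sigma \wedge Z) \to \pi_nLZ$ is onto.

For (2), let $\sigma$ be the smallest integer in the range for $n$. An element of filtration $\ge \sigma + 3c_0d$ which vanishes in $\pi_nLZ$ lifts to the source of (\ref{eq:ghost}), so it is zero.

The two filtrations used differ from $n/q$ and $\mu n$, respectively, by at most a constant multiple of $d$. Enlarging $c_1$ completes the proof.
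\end{proof}

\section{Useful facts about extended powers}\label{sec:D}

In this section a $C_p$-spectrum means a spectrum with an action of $C_p$, in the Borel sense. Let $\lambda$ be a faithful complex character of $C_p$, and let $S(r\lambda)$ be the unit sphere in $r\lambda$, a free $C_p$-complex of dimension $2r-1$. Define
$$ D^rZ = (S(r\lambda)_+ \wedge Z^{\wedge p})_{hC_p}, \qquad DZ = (Z^{\wedge p})_{hC_p}. $$
These functors commute with $L$. If the cells of $Z$ lie in dimensions $[a,a']$, then those of $D^rZ$ lie in dimensions $[pa, pa'+2r-1]$. A map $x : Z \to E$ to a non-unital $E_\infty$-ring gives maps
$$ x \cdot x : Z \wedge Z \to E, \qquad P^r(x) : D^rZ \to DZ \to DE \to E. $$

\begin{lem}\label{lem:burnside} $\quad$
\begin{enumerate}
\item If $p^e$ kills $Z$, with $e \ge 1$, then $p^{e+1}$ kills the $C_p$-spectrum $Z^{\wedge p}$, and hence $D^rZ$ and $DZ$.
\item If $x \cdot x = 0$, then $P^r(nx) = nP^r(x)$ for all $n \ge 1$.
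\end{enumerate}
\end{lem}

\begin{proof}
The $p$th smash power of $n : S \to S$ is the class of the $C_p$-set $\{1,\ldots,n\}^p$. So for any map $f$ we have an equality of equivariant maps
$$ (nf)^{\wedge p} = n f^{\wedge p} + \frac{n^p-n}{p}\,\mathrm{tr}(f^{\wedge p}), $$
where $\mathrm{tr}$ is the transfer homomorphism from non-equivariant maps to equivariant maps.

For (1), take $f = 1_Z$ and $n = p^e$, and multiply by $p$. The left side is zero, and so is the transfer term, since its coefficient is now divisible by $p^e$.

For (2), take $f = x$ and compose with the equivariant multiplication $E^{\wedge p} \to E$. The transfer term vanishes because the $p$-fold product of $x$ is non-equivariantly null.
\end{proof}

The next lemma uses Tate vanishing in the form of nilpotence of the Euler class; compare \cite{Kuhn}.

\begin{lem}\label{lem:split}
There is an integer constant $\rho \ge 1$ such that, if $p^e$ kills $Z$ and $r \ge \rho(e+1)$, then $LD^rZ \to LDZ$ has a section.
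\end{lem}

\begin{proof}
Give the $K(1)$-local ring spectrum $E = LF(V,V)$ the trivial action. The Tate spectrum
$$ E^{tC_p} = \colim_r \, (S^{r\lambda} \wedge E)^{hC_p} $$
is $K(1)$-acyclic \cite{GS}, \cite{HoveySadofsky}. It is also $K(1)$-local, since every $E$-module is $L$-local and killed by $p^2$. Hence it is zero, and the unit of $E$ dies at some stage $\rho$ of the colimit. This says that $S^0 \to S^{\rho\lambda}$ becomes equivariantly null after smashing with $LV$.

Let $U = L(Z^{\wedge p})$. By Lemma~\ref{lem:burnside}, $U$ is an equivariant retract of $U \wedge M(p^{e+1})$, which is built from $e+1$ copies of $U \wedge LV$. So $U \to S^{r\lambda} \wedge U$ is equivariantly null, and the inclusion of its fiber $S(r\lambda)_+ \wedge U \to U$ has a section. Now take homotopy orbits.
\end{proof}

\begin{lem}\label{lem:filt}
If $f : Z \to Z'$ has filtration $\ge \sigma$, then $D^rf$ has filtration $\ge p\sigma - 2r$.
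\end{lem}

\begin{proof}
Using the diagonal of $S(r\lambda)$, we may factor $D^rf$ as
$$ D^rZ \to D^r(\Hb^\sigma \wedge Z') \to D^r(\Hb^\sigma) \wedge D^rZ' \xrightarrow{\xi \wedge 1} D^rZ', $$
where $\xi$ is the composite $D^r(\Hb^\sigma) \to DS \to S$. By the compatibility of extended powers with the Adams resolution of the sphere \cite[Thm.~IV.5.2]{BMMS}, the map $\xi$ has filtration $\ge p\sigma - \dim S(r\lambda)$.
\end{proof}

We also need a form of James periodicity. Let $b \in \pi_2K$ be the Bott class.

\begin{lem}\label{lem:james}
Fix $r$. If $a \ge 0$ is divisible by a sufficiently large power of $p$, there is a natural equivalence $D^r(\Sigma^{2a}Z) \simeq \Sigma^{2ap}D^rZ$ under which
$$ P^r(b^a y) = b^{ap}P^r(y) $$
for every map $y$ from $Z$ to a non-unital $E_\infty$-$K$-algebra.
\end{lem}

\begin{proof}
The reduced $K^0$ of the lens space $B = S(r\lambda)/C_p$ is a finite $p$-group. So for some power $a_0$ of $p$, the bundle over $B$ associated to $a_0$ copies of the complex regular representation is trivial. Choose a trivialization, and use its direct sums for the multiples $a$ of $a_0$. These give the natural equivalences.

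Under them, $P^r(b^a) = b^{ap}\epsilon_a$ for a class $\epsilon_a$ in the finite $p$-group $1 + \widetilde K^0(B)$. Since power operations are multiplicative, $\epsilon_a = \epsilon_{a_0}^{a/a_0}$. This is $1$ when $a$ is sufficiently divisible by $p$, and the formula for $P^r(b^ay)$ then follows by multiplicativity again.
\end{proof}

\subsection*{Iterated extended powers}

From now on $N$ stands for $p^s$. Put $r_s = \rho(s+3)$ and define functors
$$ T_0Z = Z, \qquad T_{s+1}Z = D^{r_s}T_sZ. $$
There is a natural map from $T_sZ$ to the $s$-fold iterate $D^{\circ s}Z$. For $x : Z \to E$ as above, define $x_s : T_sZ \to E$ by
$$ x_0 = x, \qquad x_{s+1} = P^{r_s}(x_s). $$
This construction is natural in $E$, it satisfies $(x \circ f)_s = x_s \circ T_sf$, and $x_s$ factors through $D^{\circ s}Z$.

\begin{prop}\label{prop:T}
There is an integer constant $c_2 \ge 2$ such that the following hold for all $m$ and all $s \ge 0$.
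\begin{enumerate}
\item The finite spectrum $\Sigma^{-Nm}T_s(\Sigma^mV)$ is killed by $p^{s+2}$ and has cells in dimensions $[0,c_2N]$. In particular it has size $\le c_2N$.
\item The map $LT_sV \to LD^{\circ s}V$ has a section.
\item If $f$ has filtration $\ge \sigma$, then $T_sf$ has filtration $\ge (\sigma - c_2)N$.
\end{enumerate}
\end{prop}

\begin{proof}
As $r_s$ grows linearly, we may choose $c_2 \ge 2 + \sum_{s \ge 0} 2r_s/p^{s+1}$. Parts (1) and (3) then follow by induction from Lemmas~\ref{lem:burnside} and \ref{lem:filt}, noting that $s+2 \le 2N$. For (2), consider
$$ LD^{r_s}T_sV \to LDT_sV \to LDD^{\circ s}V. $$
The first map has a section by (1) and Lemma~\ref{lem:split}. The second has one by induction and the functoriality of $D$.
\end{proof}

\section{The $K(1)$-local computation}\label{sec:frob}

This section carries out steps (1) and (2) of the strategy.

\begin{prop}\label{prop:frob}
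There is a constant $c_3$ with the following property. Let $m$ be even, and divisible by $8$ if $p = 2$. Let $x : \Sigma^mV \to \Gamma$ satisfy $h(x\iota) = z/p$ with $z \in v_1^{-1}MU_*/p$. Then for every $s \ge 0$ there are an element $\gamma \in \pi_*T_s(\Sigma^mV)$ and an integer $i \le c_3N$ such that
$$ h(x_s\gamma) \doteq \frac{v_1^iz^N}{p}. $$
If $p = 2$, the degree of $\gamma$ is divisible by $8$.
\end{prop}

\subsection*{A $K(1)$-local model for the Hurewicz image}

Consider the $E_\infty$-ring
$$ R = L_{K(1)}(K \wedge MU). $$
Its homotopy is even and torsion-free, with $R_*/p = K_*MU/p$. In this ring $v_1 \doteq b^{p-1}$. By the Hattori-Stong theorem \cite{Hattori}, the map $MU_*/p \to R_*/p$ is injective. We may therefore regard $v_1^{-1}MU_*/p$ as a subring of $R_*/p$, and $v_1^{-1}MU_*/p^\infty$ as a subgroup of $R_*/p^\infty$.

Let $W$ be the pointed space $S^1 \cup_p e^2$, and let
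$$ A = F(W,R) $$
be its reduced $R$-cochains. This is a $K(1)$-local non-unital $E_\infty$-$R$-algebra. We have $\pi_nA = R_{n+2}/p$, which is zero for $n$ odd.

\begin{lem}\label{lem:model}
For $x$ as in Proposition~\ref{prop:frob}, there is a map $\hat x : \Sigma^mV \to A$ with $\hat x\iota \doteq z$ and the following property. If $\gamma \in \pi_*T_s(\Sigma^mV)$ and $\hat x_s\gamma = z'$ lies in $v_1^{-1}MU_*/p$, then $h(x_s\gamma) \doteq z'/p$.
\end{lem}

\begin{proof}
Let $G$ be the fiber of $MU \to R$. There are maps of non-unital $E_\infty$-rings
$$ \Gamma \to MU \wedge \Gamma \to G \leftarrow F(S^1,R) \leftarrow A. $$
The second exists because $MU \to R$ factors through $LMU$, and the last is restriction to $S^1 \subset W$.

Let $G'$ be the fiber of $G \to G[1/p]$. Then
$$ \pi_nG' = \coker(MU_*/p^\infty \to R_*/p^\infty)_{n+2}, $$
which is zero for $n$ odd. A map to $G$ from a rationally trivial spectrum lifts uniquely to $G'$. The lift $MU \wedge \Gamma \to G'$ induces the map coming from $v_1^{-1}MU_*/p^\infty \subset R_*/p^\infty$, so it is injective on homotopy. The lift $A \to G'$ induces $z' \mapsto \pm z'/p$.

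As $p\,\pi_mA = 0$, we can choose $\hat x$ with $\hat x\iota = \pm z$, so that $x\iota$ and $\hat x\iota$ agree in $\pi_mG'$. Since $\pi_{m+1}G' = 0$, the maps $x$ and $\hat x$ agree in $G'$, and so in $G$. By naturality $x_s$ and $\hat x_s$ agree in $G$. Their source is rationally trivial, so they agree in $G'$, and the lemma follows.
\end{proof}

\subsection*{The operation $\theta$}

Recall from \cite{Hopkins} that a class $\theta \in \pi_0L_{K(1)}\Sigma^\infty_+B\Sigma_p$ defines an operation on $\pi_0$ of $K(1)$-local $E_\infty$-rings, such that $\psi(f) = f^p + p\theta(f)$ is a ring homomorphism. On the $p$-adic $K$-theory of a space, $\psi$ is the $p$th Adams operation. The definition of $\theta$ does not use the unit.

The map $\Sigma^\infty_+BC_p \to \Sigma^\infty_+B\Sigma_p$ has a $p$-local section, so we may lift $\theta$ to $\pi_0L_{K(1)}DS$. If $Z$ is killed by a power of $p$ and $u \in \pi_0LZ$, put
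$$ \theta(u) = D(u) \circ \theta \in \pi_0LDZ. $$
Iterating gives a class $\theta^s(\iota) \in \pi_0LD^{\circ s}V$. By Proposition~\ref{prop:T}(2), it lifts to a class $\tau_s \in \pi_0LT_sV$. By construction, for every map $y : V \to A$ we have
\begin{equation}\label{eq:tau}
y_s\tau_s = \theta^s(y\iota).
\end{equation}

\begin{lem}\label{lem:theta}
For $w \in \pi_0A = R_2/p$ we have $\theta^s(w) = b^{1-N}w^N$, where the product is formed in $R_*/p$.
\end{lem}

\begin{proof}
The pinch map $W \to S^2$ induces a surjection $\widetilde R^0(S^2) \to \pi_0A$ which commutes with $\theta$. An element of $\widetilde R^0(S^2)$ has the form $bf$ with $f \in R_0$. Its $p$th power in $R^0(S^2)$ is zero, while $\psi(bf) = pb\,\psi(f)$. As there is no torsion,
$$ \theta(bf) = b\,\psi(f) \equiv bf^p \pmod p. $$
Hence $\theta^s(bf) = bf^N$ in $\pi_0A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frob}]
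Let $\hat x$ be as in Lemma~\ref{lem:model}. Since $A$ is $L$-local, $\hat x_s$ factors through $LT_s(\Sigma^mV)$. We construct a class there, adjust its degree, and then lift it.

If $p = 2$, put $a = 0$. If $p$ is odd, choose $a > 0$ with $2a \equiv m \pmod q$, divisible by $p^2$ and by a power of $p$ large enough for Lemma~\ref{lem:james} to apply with $r = r_0, \ldots, r_{s-1}$. Put $i' = (2a-m)/q$, which may be negative. The Adams map gives an equivalence
$$ v_1^{i'} : L\Sigma^{2a}V \to L\Sigma^mV. $$
Write $\hat x \circ v_1^{i'} = b^ay$ with $y : V \to A$. By (\ref{eq:v1}), we have $y\iota \doteq b^{-a}v_1^{i'}z$. Lemma~\ref{lem:james} gives equivalences
$$ LT_s(\Sigma^mV) \simeq LT_s(\Sigma^{2a}V) \simeq \Sigma^{2aN}LT_sV $$
under which $\hat x_s$ becomes $b^{aN}y_s$. Let $\gamma' \in \pi_{2aN}LT_s(\Sigma^mV)$ correspond to $\tau_s$. By (\ref{eq:tau}) and Lemma~\ref{lem:theta},
$$ \hat x_s\gamma' = b^{aN}b^{1-N}(y\iota)^N \doteq v_1^{i'N - (N-1)/(p-1)}z^N. $$

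Now choose an integer $i'' \equiv i' \pmod{p^2}$ with
$$ c_1c_2 \le i'' < c_1c_2 + p^2. $$
By Proposition~\ref{prop:T}(1), the class $\gamma'$ extends over $\Sigma^{2aN}M(p^{s+2})$. The spectrum $LM(p^{s+2})$ has a self-equivalence of degree $qp^{s+2} = qp^2N$. Composing with its $(i''-i')/p^2$th power and restricting to the bottom cell, we get a class
$$ \gamma'' \in \pi_{N(m+qi'')}LT_s(\Sigma^mV). $$
By (\ref{eq:v1}), it satisfies
$$ \hat x_s\gamma'' \doteq v_1^iz^N, \qquad i = i''N - (N-1)/(p-1). $$

The spectrum $\Sigma^{-Nm}T_s(\Sigma^mV)$ has size $\le c_2N$, and $qi''N \ge c_1c_2N$. By Proposition~\ref{prop:linear}(1), the class $\gamma''$ lifts to an element $\gamma \in \pi_*T_s(\Sigma^mV)$. Lemma~\ref{lem:model} gives the formula for $h(x_s\gamma)$, with $c_3 = c_1c_2 + p^2$. If $p = 2$, then $m + qi'' \equiv m + qi' = 0 \pmod 8$.
\end{proof}

\section{The order of the new elements}\label{sec:order}

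So far we know only that $x_s\gamma$ is killed by $p^{s+2}$. This would let us multiply it by powers of $v_1$ only in steps comparable to $N$. The next proposition removes the dependence on $s$.

\begin{prop}\label{prop:order}
There is a constant $c_4$ with the following property. Let $\ell \ge c_4$ be a multiple of $4$, let $x' : \Sigma^{m'}V \to \Gamma$ satisfy $x' \circ v_1^{3\ell} = 0$, and put $x = x' \circ v_1^{2\ell}$. Then for all $s \ge 0$ we have $x_s \cdot x_s = 0$. Moreover, $px_s = 0$ if $p$ is odd, and $4x_s = 0$ if $p = 2$.
\end{prop}

\begin{proof}
Fix $s$. For $j = 0,2,3$ put $m_j = m' + j\ell q$ and
$$ U_j = \Sigma^{-Nm_j}T_s(\Sigma^{m_j}V). $$
For $j = 2,3$, the map $T_s(v_1^{j\ell})$ desuspends to an $L$-equivalence
$$ f_j : \Sigma^{j\ell qN}U_j \to U_0. $$
By Proposition~\ref{prop:T}, it has filtration $\ge (j\ell - c_2)N$, and the function spectra
$$ Z = F(U_2 \wedge U_2,\, U_3 \wedge U_0), \qquad Z' = F(U_2 \wedge U_2,\, U_0 \wedge U_0) $$
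have size $\le 2c_2N$.

We claim that $f_2 \wedge f_2$ factors through $f_3 \wedge 1$. Since $f_3$ is an $L$-equivalence, there is a class in $\pi_{\ell qN}LZ$ whose composite with $f_3 \wedge 1$ is the localization of $f_2 \wedge f_2$. Suppose that
\begin{equation}\label{eq:ell1}
\ell q \ge 2c_1c_2.
\end{equation}
Then Proposition~\ref{prop:linear}(1) lifts this class to an element $g \in \pi_{\ell qN}Z$ of filtration $\ge (\ell - 2c_1c_2)N$. The difference
$$ f_2 \wedge f_2 - (f_3 \wedge 1) \circ g \in \pi_{4\ell qN}Z' $$
vanishes in $\pi_*LZ'$ and has filtration $\ge (4\ell - 2c_2 - 2c_1c_2)N$. By Proposition~\ref{prop:linear}(2), it is zero provided that
\begin{equation}\label{eq:ell2}
4\ell - 2c_2 - 2c_1c_2 \ge 4\ell q\mu + 2c_1c_2.
\end{equation}
Neither (\ref{eq:ell1}) nor (\ref{eq:ell2}) involves $s$ or $m'$. Since $q\mu < 1$, both hold once $\ell$ is at least some constant $c_4$. This proves the claim.

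Suppressing suspensions, we have $x_s = x'_s \circ f_2$ and $x'_s \circ f_3 = (x' \circ v_1^{3\ell})_s = 0$. Therefore
$$ x_s \cdot x_s = (x'_s \cdot x'_s) \circ (f_2 \wedge f_2) = \big((x'_s \circ f_3) \cdot x'_s\big) \circ g = 0. $$

Finally, let $n = p$ if $p$ is odd and $n = 4$ if $p = 2$. Then $nx_0 = 0$, since $n$ kills $V$. Lemma~\ref{lem:burnside}(2) gives $nx_{s+1} = P^{r_s}(nx_s)$, so $nx_s = 0$ for all $s$ by induction.
\end{proof}

We can now prove Theorem~\ref{thm:beta}, in the following more precise form.

\begin{thm}\label{thm:betaprecise}
There is an integer constant $k \ge 2$ such that
$$ \frac{v_2^{tp^{k+s}}}{p\,v_1^j} $$
lies in the image of $h$ whenever $t \ge 1$, $s \ge 0$, and $1 \le j \le p^s$, provided that $j \equiv 3 \pmod 4$ if $p = 2$.
\end{thm}

\begin{proof}
Fix a multiple $\ell$ of $4$ with $\ell \ge c_4$ and $\ell \ge c_3 + 2$. Take $k$ and $x'$ from Lemma~\ref{lem:seed}, and put $x = x' \circ v_1^{2\ell}$. By (\ref{eq:v1}), the map $x$ satisfies the hypotheses of Proposition~\ref{prop:frob} with $z \doteq v_2^{tp^k}/v_1^{\ell-\chi}$. That proposition gives an element $u = x_s\gamma \in \pi_*\Gamma$ with
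$$ h(u) \doteq \frac{v_2^{tp^{k+s}}}{p\,v_1^{j_0}}, \qquad j_0 \ge (\ell - \chi - c_3)N \ge p^s. $$
If $p = 2$, the degree $6t \cdot 2^{k+s} - 2j_0 - 2$ of $u$ is divisible by $8$, so $j_0 \equiv 3 \pmod 4$.

By Proposition~\ref{prop:order}, the element $u$ extends over a suspension of $M(p)$ if $p$ is odd, and of $M(4)$ if $p = 2$. In either case this Moore spectrum has an Adams self-map of degree $q(j_0-j)$. Precompose the extension with this self-map and restrict to the bottom cell. By (\ref{eq:v1}), a unit multiple of the resulting element has the required Hurewicz image.
\end{proof}

\section{Counting non-trivial elements in Coker $J$}\label{sec:count}

Call $n > 0$ \emph{$p$-admissible} if $p$ is odd and $n \equiv -2 \pmod q$, or if $p = 2$ and $n \equiv 0 \pmod 8$.

\begin{thm}\label{thm:count}
There are constants $c, \delta > 0$ such that
$$ \rank_p \coker J_n \ge c\log n $$
for all but $O(X^{1-\delta})$ of the $p$-admissible $n \le X$.
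\end{thm}

\begin{proof}
Let $k$ be as in Theorem~\ref{thm:betaprecise}, and put
$$ M = (p+1)p^k, \qquad Q = p^{k+3}, $$
so that $Q \ge pM$. For $p$-admissible $n$, put $\bar n = (n+2)/q$. The element of Theorem~\ref{thm:betaprecise} comes from $\pi_n\Gamma$ exactly when
$$ \bar n = Mtp^s - j. $$

Say that $i \ge 0$ is \emph{good} for an integer $\bar n \ge 0$ if
$$ \lfloor \bar n/Q^i \rfloor \equiv M-1 \pmod{pM}. $$
In that case $\lfloor \bar n/Q^i \rfloor + 1 = Mt$ with $t \equiv 1 \pmod p$. Taking $s = (k+3)i$, we get $\bar n = Mtp^s - j$ with $1 \le j \le p^s$. If $p = 2$ and $n$ is $2$-admissible, then $\bar n \equiv 1$ and $M \equiv 0$ modulo $4$, so $j \equiv 3 \pmod 4$.

Each good $i$ therefore gives an element of $h(\pi_n\Gamma)$. The exponent of $v_2$ in it has $p$-adic valuation $k + (k+3)i$, so different values of $i$ give different monomials, and these are linearly independent over $\FF_p$. By Lemma~\ref{lem:inject}, the $p$-rank of the finite group $\coker J_n$ is at least the number of good $i$.

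Let $r$ be least with $Q^r > X+2$. Choose $\bar n$ uniformly in $[0,Q^r)$, by choosing its $r$ digits in base $Q$ from the top down. Whatever the digits above position $i$ are, some value of the $i$th digit makes $i$ good, because $Q \ge pM$. Call the least such value \emph{marked}. The number of marked digits of $\bar n$ is binomially distributed, with $r$ trials and success probability $1/Q$. By Hoeffding's inequality, at most
$$ Q^r e^{-r/(2Q^2)} = O(X^{1-\delta}), \qquad \delta = \frac{1}{2Q^2\log Q}, $$
values of $\bar n$ have fewer than $r/(2Q)$ marked digits. For all other $p$-admissible $n \le X$ we have
$$ \rank_p \coker J_n \ge \frac{r}{2Q} \ge \frac{\log n}{2Q\log Q}. $$
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n \equiv 0 \pmod 8$, then $n$ is $2$-admissible and $\Phi_K = 0$. If $n \equiv 2 \pmod 4$, then $n$ is $3$-admissible and $\Phi_K$ vanishes on $3$-torsion. Apply Theorem~\ref{thm:count} at these two primes, and note that a finite abelian $p$-group of rank $\ge c\log n$ has at least $n^{c\log p}$ elements.
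\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We have $\Theta_n \ne 0$ for odd $n > 61$ \cite{WangXu}. The even $n \not\equiv 4 \pmod 8$ are handled by Theorem~\ref{thm:main} and (\ref{eq:KM}). There are $24$ classes modulo $192$ with $n \equiv 4 \pmod 8$. By \cite{BMQ}, exotic spheres exist in every dimension congruent to one of
$$ 20,\ 28,\ 52,\ 60,\ 68,\ 100,\ 116,\ 124,\ 148,\ 156,\ 164. $$
The other $13$ classes are those in the statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
The $p$-admissible integers have positive density, and $\coker J_n$ is a quotient of $\pi_n^s$. Sum the bound of Theorem~\ref{thm:count} over $X/2 < n \le X$.
\end{proof}

\subsection*{The remaining dimensions}

The table below summarizes what is now known in even dimensions.

\begin{center}
\begin{tabular}{c|c|c}
$n \bmod 8$ & $\Theta_n \ne 0$ for & source of elements \\
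\hline
$0$ & almost all $n$ & Theorem~\ref{thm:betaprecise}, $p = 2$ \\
$2$ & all $n \ge 10$ & \cite{Adams} \\
$4$ & a positive proportion of $n$ & \cite{BHHM}, \cite{BMQ} \\
$6$ & almost all $n$ & Theorem~\ref{thm:betaprecise}, $p = 3$ \\
\end{tabular}
\end{center}

An integer $n \equiv 4 \pmod 8$ is not $p$-admissible for any prime $p$, so the elements constructed here never lie in such a dimension. Whether exotic spheres exist for almost all of these $n$ remains open.

\end{document}
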